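\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}
\newcommand{\cM}{\mathcal M}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\hT}{\widehat{\bm T}}\newcommand{\hw}{\widehat\omega}
\newcommand{\GSpin}{\mathrm{GSpin}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}
\newcommand{\vol}{\mathrm{vol}}\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\ord}{\mathrm{ord}}\newcommand{\dv}{\mathrm{div}}
\newcommand{\tot}{\mathrm{tot}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
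\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{bigtheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Height pairings in all dimensions and weights]{Height pairings on orthogonal Shimura varieties\\ in all dimensions and weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be the GSpin Shimura variety of a lattice of signature $(n,2)$. A theorem of Andreatta, Goren, Howard and Madapusi Pera expresses the arithmetic intersection of special divisors with certain CM points on $M$ as the derivative of a Rankin--Selberg $L$-function. We prove such a formula for orthogonal Shimura subvarieties of every dimension, within Weil's range of convergence. The divisors may have coefficients, so that cusp forms of every weight $n/2+1+k$ occur. The formula is exact, and no condition is placed on the lattices at any prime.

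Along the way we determine the Faltings heights of the special divisors, in the form predicted by Kudla, and the arithmetic volume of $M$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Andreatta, Goren, Howard and Madapusi Pera \cite{AGHM} proved a formula of Gross--Zagier type on Shimura varieties for $\GSpin(n,2)$, which had been conjectured by Bruinier and Yang \cite{BY}. It relates the height of a cycle of CM points against a special divisor to an $L$-function of a cusp form of weight $n/2+1$. They assume that the lattice is maximal, and that the CM order is maximal of odd discriminant.

We extend their formula in two directions. The CM points become Shimura subvarieties of type $\GSpin(r,2)$ with $0\le r\le n$, and the cusp form may have any weight $n/2+1+k$ with $k\ge0$. The hypotheses on the lattice and on the order are dropped.

\subsection{The Shimura variety}

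A \emph{lattice} always carries a nondegenerate $\Z$-valued quadratic form $Q$, with bilinear form $[x,y]=Q(x+y)-Q(x)-Q(y)$. A sum over $N'\supset N$ runs over the lattices that contain $N$ with finite index.

Let $L$ be a lattice of signature $(n,2)$. Its Shimura variety has a normal integral model $\cM$ over $\Z$, with a metrized tautological bundle $\hw$ whose dual we denote by $\hT$. We write $\vol$ for degrees with respect to $\omega$, and $\hgt$ for Faltings heights with respect to $\hw$. There are special divisors $\cZ(m,\mu)$ on $\cM$, indexed by the pairs $(m,\mu)\ne(0,0)$ in $\Q_{\ge0}\times L^\vee/L$. Those with $m=0$ are vertical, and are empty if $L$ is maximal.

\subsection{Special subvarieties}

Let $L_0\subset L$ be a primitive sublattice of signature $(r,2)$, with orthogonal complement $\Lambda$. It has its own Shimura variety $Y$, and there is a finite morphism of integral models
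\[
i\colon \cY\to\cM .
\]
We put $\deg(Y)=\vol(Y)$ if $r>0$, and $\deg(Y)=\vol(Y)/2$ if $r=0$. In both cases this is the degree over the reflex field.

A lattice of signature $(r,2)$ is \emph{admissible} if $r=0$, or if its Witt index over $\Q$ is less than $r$. This is Weil's convergence condition. It excludes only the cases in which $Y$ is a modular curve or a product of two modular curves. We assume that $L_0$ is admissible.

\subsection{Harmonic modular forms}

Fix a homogeneous harmonic polynomial $h$ of degree $l$ on $\Lambda_\R$ and an integer $j\ge0$. Set
\[
k=l+2j,\qquad \kappa_0=1+\tfrac r2,\qquad \kappa_1=\tfrac{n-r}2+l,\qquad \kappa=1+\tfrac n2+k,
\]
and
\begin{equation}\label{P}
P(t,\lambda)=h(\lambda)\sum_{a+b=j}(-1)^a\binom{\kappa_0+j-1}{b}\binom{\kappa_1+j-1}{a}\,t^aQ(\lambda)^b .
\end{equation}
For $x=x_0+\lambda\in L_{0,\R}\oplus\Lambda_\R$ put $P(x)=P(Q(x_0),\lambda)$. This is a harmonic polynomial of degree $k$ on $L_\R$, and such polynomials span the $\mathrm{SO}(L_{0,\R})$-invariant ones.

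Let $\rho_L$ be the Weil representation, and let $f\in H_{2-\kappa}(\overline\rho_L)$ be a harmonic weak Maass form, with holomorphic part $\sum c_f^+(m,\mu)q^m\varphi_\mu$. The operator of Bruinier and Funke \cite{BF} sends it to a cusp form $\xi(f)\in S_\kappa(\rho_L)$. If $k=0$, the regularized theta lift $\Phi(f)$ gives the arithmetic divisor
\[
\widehat\cZ(f)=\Big(\sum_{(m,\mu)\ne(0,0)}c_f^+(-m,\mu)\,\cZ(m,\mu),\ \Phi(f)\Big)+c_f^+(0,0)\,\hT .
\]
For general $k$, the branch of $\cZ(m,\mu)$ defined by a special endomorphism $x$ is given the coefficient $x^{\otimes k}$, as in \cite{FM}. Restricting to $\cY$ and contracting with $P$ gives an ordinary arithmetic divisor class $i_P^*\widehat\cZ(f)$ on $\cY$; see \S\ref{ss:pullback}. The number we wish to compute is
\[
[\widehat\cZ(f):\cY]_P=\widehat{\deg}\big(i_P^*\widehat\cZ(f)\cdot\hw^{\,r}\big).
\]

\subsection{The $L$-function}

For $g\in S_\kappa(\rho_L)$ with coefficients $b_g(m,\mu)$, and $N\supset L_0$, define
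\begin{equation}\label{LN}
L_N(g,P,s)=\binom{\kappa-2}{j}\frac{(\kappa_0+\frac s2)_j\,\Gamma(\kappa-1-j+\frac s2)}{(4\pi)^j}
\sum_{\nu,\lambda}\frac{\overline{b_g(Q(\lambda),\nu+\lambda)}\,h(\lambda)}{(4\pi Q(\lambda))^{\kappa-1-j+s/2}} .
\end{equation}
Here $(\cdot)_j$ is the rising factorial, and the sum is over $\nu\in N/L_0$ and $0\neq\lambda\in\Lambda^\vee$ with $\nu+\lambda\in L^\vee$. This is the Rankin--Selberg convolution of $g$ with the theta series of $(\Lambda,h)$.

It has to be normalized. For a lattice $N$ of signature $(r,2)$ and a prime $p$, let $\overline N_p$ be the quotient of $N/pN$ by the subspace of isotropic vectors in its radical. Put
\[
\beta_p(N,s)=\prod_{i=1}^a(1-p^{-2i-2s})\cdot
\begin{cases}1&\text{if }\dim\overline N_p=2a+1,\\ (1+\varepsilon p^{-a-s})^{-1}&\text{if }\dim\overline N_p=2a,\end{cases}
\]
where $\varepsilon=1$ if $\overline N_p$ is split or zero, and $\varepsilon=-1$ otherwise. With $\Delta_N=[N^\vee:N]$ and $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$, set
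\[
\zeta_N(s)=\gamma_r(s)\,\Delta_N^{(r+1+s)/2}\prod_p\beta_p(N,s)^{-1},\qquad
\gamma_r(s)=2^{r(s/2-1)}\prod_{i=2}^{r+2}\Gamma_\R(s+i).
\]
Up to elementary factors $\zeta_N$ is a product of Dirichlet $L$-functions, and it is finite and nonzero at $s=0$. For $N'\supset N$ let $d_p$ be the $p$-rank of $N'/N$, and put
\[
w_{N'/N}(s)=\frac{\zeta_{N'}(s)}{\zeta_N(0)}\,[N':N]^{-s}\prod_p\prod_{i=0}^{d_p-1}(1-p^{s+i}).
\]
Note that $w_{N'/N}(0)$ is $1$ for $N'=N$, and $0$ otherwise. Finally, let
\[
\mathcal L(g,P,s)=\sum_{N\supset L_0}w_{N/L_0}(s)\,L_N(g,P,s).
\]
If $L_0$ is maximal the sum has a single term.

\subsection{The main result}

We prove the following statement in \S\ref{ss:main}.

\begin{bigtheorem}\label{A}
Let $L$ be any lattice of signature $(n,2)$, and $L_0\subset L$ any admissible primitive sublattice. For every $P$ as in \eqref{P} and every $f\in H_{2-\kappa}(\overline\rho_L)$,
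\[
[\widehat\cZ(f):\cY]_P=-\deg(Y)\cdot\mathcal L'(\xi(f),P,0).
\]
\end{bigtheorem}

The main ingredient concerns a single lattice $N$, its integral model $\cM_N$, and its special divisors $\cZ_N(m,\mu)$. Let $E_N(\tau,s)$ be the Eisenstein series of weight $1+r/2$ defined in \S\ref{ss:eis}, and put $\mathbb E_N=\sum_{N'\supset N}w_{N'/N}(s)E_{N'}(\tau,s)$.

\begin{bigtheorem}\label{B}
For every admissible $N$, the series
\begin{equation}\label{BN}
B_N=\frac1{\deg(M_N)}\Big(-\hgt(\cM_N)\,\varphi_0+\sum_{(m,\mu)\ne(0,0)}\hgt(\cZ_N(m,\mu))\,q^m\varphi_\mu\Big)
\end{equation}
is the holomorphic part of $-\mathbb E_N'(\tau,0)$. In particular, if $r>0$ then
\[
\hgt(\cM_N)/\vol(M_N)=\sum_{N'\supset N}w'_{N'/N}(0),
\]
which equals $\zeta_N'(0)/\zeta_N(0)$ when $N$ is maximal.
\end{bigtheorem}

\begin{remark}
If $r=0$ then every $L_N$ vanishes at $s=0$, so $\mathcal L'(\xi(f),P,0)$ is simply the central derivative $L_{L_0}'(\xi(f),P,0)$. Theorem A of \cite{AGHM} is the case in which $r=k=0$, the lattice $L$ is maximal, and the even Clifford algebra of $L_0$ is a maximal order of odd discriminant. For CM points of general conductor on unitary Shimura varieties, see \cite{Guo}.
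\end{remark}

\begin{remark}
On modular curves, formulas of higher weight go back to Zhang \cite{Zh}; see also \cite{BEY,DP}, and \cite{Liu} for unitary groups. For $r=0$ and $h=1$, the archimedean part of Theorem \ref{A} was computed for all $n$ by Bruinier, Ehlen and Yang \cite{BEY}. We take the use of Rankin--Cohen brackets from them.
\end{remark}

\begin{remark}
A relation like Theorem \ref{B} was predicted by Kudla \cite{Ku}; see also \cite{BK}. Earlier cases with $r>0$ include Shimura curves \cite{KRY} and Hilbert modular surfaces of prime discriminant \cite{BBK}. H\"ormann \cite{Hor} treated all dimensions, modulo the logarithms of a finite set of bad primes. A unitary analogue is proved in \cite{BH}. Like \cite{BBK,Hor,BH}, we use Borcherds products and induction on the dimension.
\end{remark}

\begin{remark}
If $L_0$ is not admissible then $\Phi(f)$ is in general not integrable over $Y(\C)$, and we prove nothing. For $k>0$ our pairing is an Arakelov pairing on the given integral model. We make no comparison with Beilinson--Bloch heights.
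\end{remark}

The paper is organized as follows. In \S\ref{s:geom} we embed an arbitrary lattice in a unimodular one, and prove that the resulting special cycle is flat over $\Z$. In \S\ref{s:an} we integrate $\Phi(f)$ over $Y(\C)$, following \cite{Ku,Sch,BY}. In \S\ref{s:deg} we define the pairing, and express it through the difference between $B_N$ and the holomorphic part of $-E_N'(\tau,0)$.

This difference is determined in \S\ref{s:heights}, without computing the deformations of any endomorphism of a CM elliptic curve. Borcherds products show that it is modular. Here we vary the unimodular lattice, in the spirit of the embedding trick of \cite{Bor,HM2}. The linear independence of the numbers $\log p$ then lets us separate the primes. For $r=0$ we finish with an uncertainty principle, an idea which plays a similar role in \cite{LZ}. For $r>0$ a Hecke correspondence shows that the difference is an Eisenstein series, and flatness determines its constant term.

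\section{The GSpin Shimura variety and its special cycles}\label{s:geom}

\subsection{The complex Shimura variety}

Let $N$ be a lattice of signature $(r,2)$, with Clifford algebra $C(N)$. Put $G_N=\GSpin(N_\Q)$ and $K_N=G_N(\A_f)\cap C(\widehat N)^\times$. Let $\cD_N$ be the space of isotropic lines $\C z\subset N_\C$ with $[z,\overline z]<0$, which we also view as oriented negative planes. The orbifold
\[
M_N(\C)=G_N(\Q)\backslash\cD_N\times G_N(\A_f)/K_N
\]
has a canonical model $M_N$ over $\Q$. For $r=0$ this is the usual model over an imaginary quadratic field, regarded over $\Q$. We write analytic formulas on the component $g=1$; on the others $N$ is to be replaced by $gN$.

The Kuga--Satake abelian scheme $A_N\to M_N$ has homology $C(N)$. It carries a right action of $C(N)$ and a grading involution $\epsilon$. The bundle $\omega$ has fiber $\C z$ and metric $\|z\|^2=-[z,\overline z]/(4\pi e^\gamma)$, where $\gamma$ is Euler's constant. If $x_z$ denotes the projection of $x\in N_\R$ to the plane $z$, then
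\begin{equation}\label{proj}
-4\pi e^\gamma Q(x_z)=|[x,z]|^2/\|z\|^2 .
\end{equation}
We put $\Omega=c_1(\hw)$, so that $\vol(Z)=\int_{Z(\C)}\Omega^{\dim Z}$.

\subsection{Unimodular lattices}\label{ss:uni}

Let $L^\diamond$ be unimodular of signature $(2e-2,2)$, with $e\ge6$. It is determined by $e$, and $L^\diamond_p\simeq\mathbb H^e$ is a sum of hyperbolic planes. By Witt's theorem, an isometry between primitive submodules of $L_p^\diamond$ extends to $L_p^\diamond$. We use the following facts. The first three are in \cite{Kis,KM,MP}, \cite[\S2]{AGHM} and \cite[\S6]{HM}, and the last is in \cite[\S5]{MP2}.
\begin{enumerate}
\item The normalization $\cM^\diamond$ in $M_{L^\diamond}$ of a Siegel moduli stack is smooth over $\Z$, and carries the Kuga--Satake scheme $\cA^\diamond$. Each homological realization $\bm H$ of $\cA^\diamond$ has a local direct summand $\bm V\subset\underline{\End}(\bm H)$ of rank $2e$, which is self-dual for $Q(x)=x\circ x$. These summands correspond under the comparison isomorphisms.
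\item The bundle $\omega=\mathrm{Fil}^1\bm V_{\rm dR}$ is an isotropic line. Its action gives $\omega\otimes\mathrm{Lie}(\cA^\diamond)\simeq\mathrm{Fil}^0\bm H_{\rm dR}$. The Gauss--Manin connection identifies the tangent bundle with $\underline{\Hom}(\omega,\omega^\perp/\omega)$.
\item An endomorphism is \emph{special} if its Betti or crystalline realizations lie in $\bm V$. This is an open and closed condition. Over a connected base $S$ the special endomorphisms form a positive definite lattice $V(\cA_S^\diamond)$, and they give horizontal sections of $\omega^\perp$. Those of norm $m>0$ are classified by a finite unramified $\cM^\diamond$-stack. \'Etale locally, the locus to which $x\neq0$ deforms is a Cartier divisor, with ideal $I_x$ say. Pairing with the parallel extension of $x$ gives an isomorphism
\begin{equation}\label{conormal}
\omega/I_x\omega\simeq I_x/I_x^2 .
\end{equation}
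\item Zarhin's trick maps $\cM^\diamond$ to a moduli space of principally polarized abelian varieties, whose Hodge bundle pulls back to a power of $\omega$. Let $\cM^{\diamond*}$ be the normalization of its minimal compactification in the coarse space of $\cM^\diamond$. Then every fiber over $\Z$ of the boundary of $\cM^{\diamond*}$ has dimension at most one.
\end{enumerate}

\subsection{Integral models and special divisors}\label{ss:models}

Every $N$ is a primitive sublattice of $L^\diamond$ once $e$ is large \cite{Nik}. Put $\Sigma=N^\perp$. For $\mu\in N^\vee$ choose $\tilde\mu\in\Sigma^\vee$ with $\mu+\tilde\mu\in L^\diamond$. This identifies $N^\vee/N$ with $\Sigma^\vee/\Sigma$, reversing the sign of $Q$.

Let $\cM_N$ be the normalization of $\cM^\diamond$ in $M_N$. The left $C(N)$-module $C(L^\diamond)$ has a basis containing $1$, so $A_N$ is a direct factor of the pullback of $\cA^\diamond$. It therefore extends to an abelian scheme $\cA_N$, and over $\cM_N$ we have $\cA^\diamond=\cA_N\otimes_{C(N)}C(L^\diamond)$. A vector $y\in\Sigma$ acts by the special endomorphism $a\otimes c\mapsto\epsilon(a)\otimes yc$. As in \cite[\S2.6]{AGHM}, for $S\to\cM_N$ we put
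\[
V_{N,\mu}(S)=\{x\in V(\cA^\diamond_S)_\Q:\ x\perp\Sigma,\ \ x+\tilde\mu\in V(\cA_S^\diamond)\}.
\]
Let $\cZ_N(m,\mu)$ classify the elements of norm $m$. It is empty unless $m\in Q(\mu)+\Z$. For $(m,\mu)\ne(0,0)$ it is a Cartier divisor, whose branches are pulled back from $\cM^\diamond$.

The divisor $\cZ_N(0,\nu)$ is the locus where the quasi-endomorphism $\tilde\nu$ is integral. It depends only on the subgroup generated by $\nu$. Looking at $\ell$-adic realizations, one sees that it is empty unless $\nu$ has prime power order.

\begin{lemma}\label{indep}
The model $\cM_N$, the bundle $\omega$, and the divisors $\cZ_N(m,\mu)$ do not depend on the embedding $N\subset L^\diamond$.
\end{lemma}

\begin{proof}
For $S$ normal and flat over $\Z$, a map $S_\Q\to M_N$ extends to $S\to\cM_N$ exactly when the pullback of $A_N$ extends to an abelian scheme over $S$. This characterizes $\cM_N$. The extension of $\omega$ is characterized by $\omega\otimes\mathrm{Lie}(\cA_N)\simeq\mathrm{Fil}^0\bm H_{\rm dR}(\cA_N)$.

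The special quasi-endomorphisms orthogonal to $\Sigma$ are the $x\otimes1$, where the realization of $x\in\End(\cA_{N,S})_\Q$ lies in the subspace attached to $N_\Q\subset\End(C(N_\Q))$. At a closed point of characteristic $p$, this subspace is obtained from a lift to characteristic zero by the crystalline comparison isomorphism. So it does not involve $L^\diamond$. Finally,
\[
(x+\tilde\mu)(a\otimes c)=(x(a)-\epsilon(a)\mu)\otimes c+\epsilon(a)\otimes(\mu+\tilde\mu)c .
\]
Hence $x\in V_{N,\mu}(S)$ if and only if $a\mapsto x(a)-\epsilon(a)\mu$ is an endomorphism of $\cA_{N,S}$.
\end{proof}

For $g\in G_N(\A_f)$, right translation identifies $\cM_{gN}$ with $\cM_N$, together with $\hw$ and the special divisors. It is enough to see this for $L^\diamond$. There the two Kuga--Satake schemes are related, for each $p$, by a prime-to-$p$ isogeny that commutes with $\bm V$.

For $L_0\subset L$ as in the introduction we put $\cM=\cM_L$ and $\cY=\cM_{L_0}$. The model used in \cite{AGHM} is an open substack of this $\cM$. Using one $L^\diamond$ for both lattices gives the morphism $i$. It also gives, directly from the definitions,
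\begin{equation}\label{decomp}
V_{L,\mu}(S)=\bigsqcup_{(\nu,\lambda)\in(\mu+L)/L_0}\big(V_{L_0,\nu}(S)+\lambda\big)
\end{equation}
for connected $S\to\cY$. Here we view $L^\vee/L_0$ inside $(L_0^\vee/L_0)\oplus\Lambda^\vee$.

\subsection{Special cycles}\label{ss:cycles}

Keep $N\subset L^\diamond$ and $\Sigma=N^\perp$, of rank $d=2e-2-r$. Let $\cZ(\Sigma)\to\cM^\diamond$ classify the isometric maps $\Sigma\to V(\cA_S^\diamond)$. \'Etale locally it is cut out by $d$ equations.

Overlattices $\Sigma'\supset\Sigma$ correspond to overlattices $N'\supset N$. Gluing $\Sigma'$ to $N'$ shows that $\Sigma'$ again embeds primitively in $L^\diamond$. The complex uniformization gives, as in \cite[\S2.3]{HM2},
\begin{equation}\label{generic}
\cZ(\Sigma)_\Q=\bigsqcup_gM_{N_g},\qquad N_g=N_\Q\cap gL^\diamond,
\end{equation}
where $g$ runs over the classes in $G_N(\A_f)\backslash G_{L^\diamond}(\A_f)/K_{L^\diamond}$ with $\Sigma\subset gL^\diamond$. The overlattice $\Sigma_g=\Sigma_\Q\cap gL^\diamond$ corresponds to some $N'\supset N$, and $N_g^\vee/N_g=N'^\vee/N'$. Thus $\cZ_{N_g}(m,\mu)$ makes sense for $\mu\in N^\vee/N$, if we declare it empty when $\mu\notin N'^\vee$.

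The next proof uses the method of Ogus \cite{Og}. Compare \cite[\S7]{HM}, and the horizontal lattices of \cite{LZ}.

\begin{proposition}\label{flat}
The stack $\cZ(\Sigma)$ is flat over $\Z$. It is therefore a reduced local complete intersection, with normalization $\bigsqcup_g\cM_{N_g}$.
\end{proposition}

\begin{proof}
It suffices to show that every reduced irreducible component $X$ of $\cZ(\Sigma)_{\F_p}$ has dimension at most $r$. Let $\Bbbk$ be an algebraic closure of its function field, $W=W(\Bbbk)$, and $H=\bm V_{\rm crys}(W)$. The Frobenius $\phi$ is a semilinear isometry of $H[1/p]$. The lattice $H_1=H+\phi^{-1}H$ contains $H$ with colength one, and $pH_1/pH=\omega$.

Put $J=V(\cA_\Bbbk^\diamond)\supset\Sigma$. Then $J_p$ is saturated in $U=H^{\phi=1}$. Every endomorphism of $\cA^\diamond_\Bbbk$ is defined over a separable extension of the function field, and is horizontal there. So the generic tangent space of $X$, as a subspace of $\Hom(\omega,\omega^\perp/\omega)$, is orthogonal to $J$. If $J\otimes\Bbbk\to\omega^\perp/\omega$ is injective, this gives $\dim X\le 2e-2-d=r$.

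Suppose it is not, so that $H'=H_1\cap p^{-1}J_W$ strictly contains $J_W$. If $H'$ were contained in $H$, then $\phi^{-1}H'\subset H'$. So $H'$ would be spanned by $\phi$-invariants, contradicting saturation. Hence $H_1\subset H+p^{-1}J_W$, and this last lattice is stable under $\phi^{-1}$. It follows that $H_\infty=\sum_{i\ge0}\phi^{-i}H$ is a $\phi$-stable lattice with $pH_\infty\subset H$.

In particular $\cA^\diamond_\Bbbk$ is supersingular, so $U\subset\End(\cA_\Bbbk^\diamond)\otimes\Z_p$, and the tangent space is orthogonal to $U$. Moreover $U_W=H_\infty^\vee$, as both are the largest $\phi$-stable sublattice of $H$. The orthogonal complement of $U$ in $H/pH$ is thus $pH_\infty/pH$. With $\sigma$ the length of $H_\infty/H$, we get
\[
\dim X\le\sigma-1 .
\]

It remains to show that $\sigma\le r+1$. We have $pH_\infty\subset H_\infty^\vee$, and $H_\infty$ is generated by vectors of integral norm. So $pQ$ is integral on $H_\infty$. Therefore $U=U_0\oplus U_1(p)$, with $U_0$ and $U_1$ self-dual of ranks $2e-2\sigma$ and $2\sigma$. The images of $H$ and $\phi^{-1}H$ in $H_\infty/H_\infty^\vee\simeq U_1\otimes\Bbbk$ are maximal isotropic, and meet in codimension one. Frobenius thus interchanges the two families of such subspaces, and $U_1$ is not split.

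The center $\Q\times\Q$ of the even Clifford algebra of $L_\Q^\diamond$ acts by quasi-endomorphisms of $\cA^\diamond$, so its crystalline realization is fixed by $\phi$. This means that $U[1/p]$ has trivial discriminant. Hence $U_0$ is not split either.

Now assume $\sigma\ge r+2$. Then $e\ge r+2$, and by Witt's theorem $N_p$ lies in a summand $\mathbb H^{r+2}$ of $L_p^\diamond$. So $\Sigma_p$, and hence $U$, contains $\mathbb H^{e-r-2}$. Its reduction injects into $U_0/pU_0$, which has dimension at most $2(e-r-2)$. This makes $U_0$ split, a contradiction.
\end{proof}

\begin{proposition}\label{cycles}
The following identities of cycles hold on $\cM^\diamond$.
\begin{enumerate}
\item Let $\Sigma_1=\Sigma\oplus\Z y$ be a primitive positive definite sublattice of $L^\diamond$. Let $m$ and $\mu$ be the norm and the coset of the projection of $y$ to $N^\vee$. Then $\cZ(\Sigma_1)=\sum_g\cZ_{N_g}(m,\mu)$.
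\item Let $\nu\in N^\vee/N$ have order $t$ and integral norm, and put $\Sigma^+=\Sigma+\Z\tilde\nu$. Then the sum of the $\cZ_{N_g}(0,\nu)$ over those $g$ with $\tilde\nu\notin\Sigma_g$ is the divisor of the constant $t$ on $\cZ(\Sigma^+)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (i), $\cZ(\Sigma_1)$ is a Cartier divisor on $\cZ(\Sigma)$, and the right side is its pullback to the normalization.

In (ii), $\cZ(\Sigma^+)$ is a closed substack of $\cZ(\Sigma)$, and its pullback to $\cM_{N_g}$ is $\cZ_{N_g}(0,\nu)$. Choose a basis $x_1,\dots,x_d$ of $\Sigma^+$ such that $tx_1,x_2,\dots,x_d$ is a basis of $\Sigma$. Near a point of $\cZ(\Sigma^+)$, let $\eta_i$ generate $I_{x_i}$, and let $\eta_1\eta$ generate $I_{tx_1}$. By \eqref{conormal}, $\eta$ is a unit multiple of $t$ modulo $\eta_1$. Inside the complete intersection $\eta_2=\dots=\eta_d=0$ we have $\cZ(\Sigma)=\dv(\eta_1)+\dv(\eta)$ and $\cZ(\Sigma^+)=\dv(\eta_1)$. The sum in question is the divisor of $\eta_1$ on $\dv(\eta)$. This equals the divisor of $\eta$ on $\dv(\eta_1)$.
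\end{proof}

\section{Harmonic modular forms and Green functions}\label{s:an}

\subsection{Vector valued modular forms}

Let $\rho_N$ be the Weil representation on the functions on $N^\vee/N$, normalized as in \cite{Bor}. This space has the basis $\{\varphi_\mu\}$ of delta functions, and the bilinear pairing $\{\cdot,\cdot\}$ for which that basis is orthonormal. For $N'\supset N$ we regard functions on $N'^\vee/N'$ as functions on $N^\vee/N$ supported on $N'^\vee$. This respects the Weil representations. We write $\tau=u+iv$.

The first lemma is a weak form of the basis problem, for which see \cite{Mul}.

\begin{lemma}\label{span}
Consider the positive definite lattices $\Sigma$ of rank at least $10$ that are equipped with an anti-isometry $\mu\mapsto\tilde\mu$ from $N^\vee/N$ to $\Sigma^\vee/\Sigma$. Over the field of Puiseux series in $q$, their theta series $\Theta_\Sigma=\sum_\mu\sum_{x\in\tilde\mu+\Sigma}q^{Q(x)}\varphi_\mu$ span the even functions on $N^\vee/N$.
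\end{lemma}

\begin{proof}
Every discriminant form belongs to some positive definite $\Sigma$ \cite{Nik}. We first show, by the argument of Conway and Thompson, that the minimum of $\Sigma^\vee$ can be made arbitrarily large. By Siegel's formula, the average theta series over the genus of $\Sigma\oplus E_8^a$ is an Eisenstein series, of weight $w$ say. Its coefficients of index $m>0$ are at most $(2\pi)^wm^{w-1}\zeta(w-1)/\Gamma(w)$. This tends to $0$ as $a\to\infty$, which proves the claim. So $\Theta_\Sigma$ can be $q$-adically as close to $\varphi_0$ as we wish.

Given $\mu$, choose $\Sigma$ with a primitive vector $x\in\Sigma^\vee$ in the coset $\tilde\mu$. This is possible after adding $E_8$. The lattice $\Sigma$ is glued from $\Sigma\cap\Q x$ and $\Sigma\cap x^\perp$. Replace the second piece by a lattice with the same discriminant form, whose dual has minimum greater than $Q(x)$. The new theta series is $\varphi_0+q^{Q(x)}(\varphi_\mu+\varphi_{-\mu})$ plus higher terms. Hence the span contains a series with leading term $\varphi_\mu+\varphi_{-\mu}$, for every $\mu$.
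\end{proof}

\begin{lemma}\label{uncertainty}
Let $N$ have signature $(0,2)$, and let $p$ be a prime. Let $F\in M_1(\rho_N)$, and suppose that its coefficient $F(m,\mu)$ vanishes whenever $m>0$ is represented by $N_{\Q_p}$. Then $F=0$.
\end{lemma}

\begin{proof}
Suppose $F\ne0$. A nonzero component $F_\mu$ is not constant, so $F(m,\mu)\ne0$ for some $m>0$ that is not represented. Then $N_{\Q_p}\oplus\langle-m\rangle$ is anisotropic, and the vector $(\mu,1)$ has integral norm. In an anisotropic space, Hensel's lemma gives
\[
2\,\ord_p[x,y]\ge\ord_pQ(x)+\ord_pQ(y).
\]
Thus $J=\{y\in N_{\Q_p}:\ord_pQ(y)\ge-1\}$ is a module between $N_p$ and $N_p^\vee$, and $[\mu,J]\subset\Z_p$.

So $F(\tau)$ is supported on the annihilator of $J/N_p$ for every $\tau$. It is a multiple of the Fourier transform of $F(-1/\tau)$, so it is also invariant under $J/N_p$. For $F_\mu\ne0$ and $y\in J$ this forces $Q(\mu+y)\equiv Q(\mu)$, whence $Q(y)\in\Z_p$.

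It follows that $N_{\Q_p}$ represents no number of odd valuation. It is therefore the unramified norm form, and $J$ is self-dual. Now the components of $F$ have a level $D$ prime to $p$, and by hypothesis their exponents lie in $(p/D)\Z$. So $v|F_\mu|^2$ is invariant under $\Gamma(D)$ and under $\tau\mapsto\tau+D/p$. These generate a group containing an element of trace $2+D^2/p$. Such a group is not discrete, and hence is dense in $\SL_2(\R)$. Thus $v|F_\mu|^2$ is constant, and $F_\mu=0$.
\end{proof}

\subsection{Green functions}

Fix $f\in H_{2-\kappa}(\overline\rho_L)$, and abbreviate $c(x)=c_f^+(-Q(x),x)$ for $x\in L^\vee$. For $z\in\cD_L$ write $x=x^++x_z$. Let $P_z$ be a harmonic polynomial of degree $k$ on $L_\R$ that is invariant under the rotations of the plane $z$. Expand it, and define $P_z^{[v]}$, by
\[
P_z(x)=\sum_iP_i(x^+)\,Q(x_z)^i,\qquad P_z^{[v]}(x)=\sum_i\frac{i!}{(4\pi v)^i}P_i(x^+).
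\]
Harmonicity says that $P_i=(-\Delta/2)^iP_0/i!^2$, where $\Delta$ is the Laplacian of $z^\perp$. So $P_z^{[v]}=\exp(-\Delta/8\pi v)P_0$, and by \cite[Theorem 4.1]{Bor}
\[
\theta_L(\tau,z,P_z)=v\sum_{x\in L^\vee}P_z^{[v]}(x)\,e^{4\pi vQ(x_z)}q^{Q(x)}\varphi_x
\]
transforms with weight $\kappa-2$ and representation $\rho_L$. Let $\mathcal F_T$ be the standard fundamental domain truncated at height $T$, and put
\[
\Phi(f,z,P_z)=\lim_{T\to\infty}\Big(\int_{\mathcal F_T}\{f,\theta_L(\tau,z,P_z)\}\frac{du\,dv}{v^2}-\log T\sum_{x\perp z}c(x)P_z(x)\Big).
\]
This is defined at every $z$, including the points of the special divisors. For $k=0$ it is the function $\Phi(f)$ of \cite{BY,AGHM}.

\begin{proposition}\label{sing}
Let $P_z$ vary smoothly near $z_0$. The function
\[
\Phi(f,z,P_z)+\sum_{0\ne x\perp z_0}c(x)P_z(x)\log|4\pi e^\gamma Q(x_z)|
\]
extends smoothly from the complement of the special divisors to a neighborhood of $z_0$. The extension has the value $\Phi(f,z_0,P_{z_0})$ at $z_0$.
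\end{proposition}

\begin{proof}
Integrate first in $u$ over the region $v\ge1$, as in \cite[Theorem 6.2]{Bor}. All contributions are smooth near $z_0$, except those of the finitely many $0\ne x\perp z_0$ with $c(x)\ne0$. Such an $x$ contributes
\[
c(x)\sum_i\frac{i!}{(4\pi)^i}P_i(x^+)\int_1^\infty e^{-av}v^{-i-1}dv,\qquad a=-4\pi Q(x_z),
\]
where the integral is regularized to $0$ if $a=i=0$. Adding $(-a)^i\log(e^\gamma a)/i!$ to the integral gives an entire function of $a$. Its value at $0$ is $1/i$ for $i>0$, and $0$ for $i=0$, in agreement with the regularized integral. The added terms sum to $c(x)P_z(x)\log(e^\gamma a)$.
\end{proof}

\subsection{Eisenstein series}\label{ss:eis}

Let $N$ be admissible of signature $(r,2)$, and put
\[
E_N(\tau,s)=\sum_{\delta\in\Gamma_\infty\backslash\SL_2(\Z)}(v^{s/2}\varphi_0)\big|_{\kappa_0,\rho_N}\delta,
\]
where $\Gamma_\infty$ is the upper triangular subgroup. The facts below are in \cite[\S2]{BY} for $r=0$, and in \cite{Ku} for $r>0$. For the Fourier expansion see also \cite{BK,KY}.

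The series is holomorphic at $s=0$. Its value there is $0$ if $r=0$. If $r>0$ it is a holomorphic modular form with constant term $\varphi_0$. The Siegel--Weil formula reads
\begin{equation}\label{SW}
\frac1{2\deg(M_N)}\int_{M_N(\C)}\theta_N(\tau,z,1)\,\Omega^r=-2iv^2\frac{\partial}{\partial\overline\tau}E_N'(\tau,0).
\end{equation}
For positive $m\in Q(\mu)+\Z$, the coefficient of $q^m\varphi_\mu$ in $E_N(\tau,s)$ is
\[
\frac{e_N(m,\mu,s)}{\Gamma(s/2)}\int_0^\infty e^{-t}\Big(1+\frac t{4\pi mv}\Big)^{(r+s)/2}t^{s/2}\frac{dt}t,
\]
where
\begin{equation}\label{euler}
e_N(m,\mu,s)=-\frac{2^{\kappa_0}\,m^{(r+s)/2}}{\Gamma_\R(s+r+2)\sqrt{\Delta_N}}\prod_p\alpha_p(N,m,\mu,s).
\end{equation}
Here $\alpha_p\in\Q[p^{-s}]$. For $s\in\Z_{\ge0}$ it is the density of $Q$ at $m$ on the coset $(\mu+N_p)\oplus\mathbb H^s$, which is given measure one. If $r>0$ then
\begin{equation}\label{volume}
\vol(\cZ_N(m,\mu))=-e_N(m,\mu,0)\,\vol(M_N),
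\end{equation}
and in particular $e_N(m,\mu,0)\in\Q$.

Let $a_N(m,\mu,v)$ be the coefficient of $q^m\varphi_\mu$ in $E_N'(\tau,0)$. For $m<0$ it is $O(e^{2\pi mv})$, uniformly for $v\ge1/2$. For $m\ge0$,
\begin{equation}\label{asymp}
a_N(m,\mu,v)=a_N(m,\mu)+\delta_{(m,\mu),(0,0)}\frac{\vol(M_N)}{2\deg(M_N)}\log v+O(v^{-1/2}).
\end{equation}
These estimates may be differentiated in $v$. We have $a_N(m,\mu)=e_N'(m,\mu,0)$ for $m>0$, and $a_N(0,\mu)=0$ if $r>0$. The \emph{holomorphic part} of $E_N'(\tau,0)$ is
\[
\cE_N=\sum_{m\ge0}\sum_\mu a_N(m,\mu)\,q^m\varphi_\mu .
\]
We extend this term linearly, a holomorphic form being its own holomorphic part.

\subsection{The Rankin--Selberg integral}

Put $\partial=(2\pi i)^{-1}\partial/\partial\tau$. For $F=\sum F_\nu\varphi_\nu$, with $\nu\in L_0^\vee/L_0$, define
\[
[F]_P=\sum_{(\nu,\lambda)\in L^\vee/L_0}\big(P(\partial,\lambda)F_\nu\big)\,q^{Q(\lambda)}\varphi_{\nu+\lambda}.
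\]
By \eqref{P}, this is the $j$-th Rankin--Cohen bracket of $F$ with the theta series of $(\Lambda,h)$. It sends smooth forms of weight $\kappa_0$ for $\rho_{L_0}$ to smooth forms of weight $\kappa$ for $\rho_L$. For a $q$-series $F$, let $\langle f,F\rangle_P$ be the constant term of $\{f^+,[F]_P\}$. Explicitly,
\[
\langle f,F\rangle_P=\sum_{m\ge0}\ \sum_{(\nu,\lambda)\in L^\vee/L_0}c_f^+(-m-Q(\lambda),\nu+\lambda)\,P(m,\lambda)\,F(m,\nu).
\]

Unfolding gives
\begin{equation}\label{unfold}
L_N(g,P,s)=\int_{\mathcal F_\infty}\{\overline g,[E_N(\cdot,s)]_P\}\,v^{\kappa-2}du\,dv .
\end{equation}
Indeed $\partial^av^\sigma=(-\sigma)_a(4\pi)^{-a}v^{\sigma-a}$. With $c_a$ the numerical coefficients in \eqref{P}, the factor in \eqref{LN} then comes from the Pfaff--Saalsch\"utz identity
\[
\sum_ac_a(-\sigma)_a\Gamma(\sigma+\kappa-1-a)=\binom{\kappa-2}j(\sigma+\kappa_0)_j\,\Gamma(\sigma+\kappa-1-j).
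\]
For smooth $G$ of weight $\kappa$ and representation $\rho_L$, Stokes' theorem applied to $\{f,G\}d\tau$ gives
\begin{equation}\label{stokes}
\int_{\mathcal F_T}\Big\{f,-2i\frac{\partial G}{\partial\overline\tau}\Big\}du\,dv
=\int_0^1\{f,G\}(u+iT)\,du-\int_{\mathcal F_T}\{\overline{\xi(f)},G\}v^{\kappa-2}du\,dv .
\end{equation}

\begin{proposition}\label{green}
The function $\Phi(f,z,P)$ is integrable over $Y(\C)$, and
\[
\frac1{2\deg(Y)}\int_{Y(\C)}\Phi(f,z,P)\,\Omega^r=\langle f,\cE_{L_0}\rangle_P-L'_{L_0}(\xi(f),P,0).
\]
\end{proposition}

\begin{proof}
For $z\in\cD_{L_0}$ and $x=x_0+\lambda$, the number $i!P_i(x^+)$ is the $i$-th derivative of $P(t,\lambda)$ at $t=Q(x_0^+)$. Since $\partial^iv^{-1}=i!(4\pi v)^{-i}v^{-1}$, the Leibniz rule gives
\[
\theta_L(\tau,z,P)=v^2\,[v^{-2}\theta_{L_0}(\tau,z,1)]_P .
\]
The bracket commutes with $\partial/\partial\overline\tau$. So by \eqref{SW} the integral of this kernel over $Y(\C)$, divided by $2\deg(Y)$, is $-2iv^2\partial G/\partial\overline\tau$ with $G=[E'_{L_0}(\cdot,0)]_P$.

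Apply \eqref{stokes}. Apart from its finitely many holomorphic terms of index $\le0$, the form $f$ decays exponentially. By \eqref{asymp} the boundary integral is therefore
\[
\langle f,\cE_{L_0}\rangle_P+\frac{\vol(Y)}{2\deg(Y)}\langle f,\varphi_0\rangle_P\log T+o(1).
\]
The logarithm is the one removed in the definition of $\Phi$, for almost every $z\in\cD_{L_0}$. The last term of \eqref{stokes} is evaluated by \eqref{unfold}.

It remains to justify integrating over $Y(\C)$ before letting $T\to\infty$. By Weil's criterion, theta series of Schwartz functions are absolutely integrable over $Y(\C)$. This disposes of $\mathcal F_1$, and of the decaying part of $f$. A term $q^{-m}\varphi_\mu$ of $f$ with $m\ge0$ contributes
\[
\int_1^T\sum_{x\in\mu+L,\ Q(x)=m}P^{[v]}(x)\,e^{4\pi vQ(x_z)}\frac{dv}v .
\]
The finitely many summands with $x_0=0$ do not depend on $z$. The others are $O(e^{2\pi vQ(x_z)})$, because $Q(x^+)=m-Q(x_z)$. By \eqref{SW},
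\[
\int_{Y(\C)}\sum_{x_0\in\nu+L_0,\ Q(x_0)=m_0}e^{4\pi vQ(x_{0,z})}\,\Omega^r=2\deg(Y)\,v\frac{\partial}{\partial v}a_{L_0}(m_0,\nu,v).
\]
Once $x_0=0$ is removed, this is integrable against $dv/v$ on $[1/2,\infty)$, and the integral decays exponentially as $m_0\to-\infty$. So we may sum over $\lambda$ and apply dominated convergence.
\end{proof}

\subsection{Local densities}

Put $\zeta_N^{\tot}(s)=\sum_{N'\supset N}[N':N]^{-s}\zeta_{N'}(s)$. The next identity is close to the orbit equation of \cite{Hor}.

\begin{lemma}\label{density}
In the situation of Proposition \ref{cycles}(i), put $N_1=\Sigma_1^\perp$. Then
\[
\zeta^{\tot}_{N_1}(s)=-\sum_{N'\supset N}[N':N]^{-s}\zeta_{N'}(s)\,e_{N'}(m,\mu,s),
\]
where the terms with $\mu\notin N'^\vee$ are zero.
\end{lemma}

\begin{proof}
Both sides are Euler products with rational local factors, so we may take $s$ to be a positive integer. Let $\alpha_p(\Sigma,s)$ be the density of the isometric maps $\Sigma_p\to L_p^\diamond\oplus\mathbb H^s$.

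The primitive maps form a smooth scheme, so their density is computed modulo $p$. There they form one orbit under the finite orthogonal group, by Witt's theorem. The standard count \cite[\S\S1.3, 5.6]{Kit} gives the density $\beta_p(L^\diamond,s)/\beta_p(N,s)$. Sorting all maps by the saturation $\Sigma'$ of their image gives
\begin{equation}\label{alpha}
\prod_p\frac{\alpha_p(\Sigma,s)}{\beta_p(L^\diamond,s)}=\sum_{N'\supset N}\frac{[N':N]^{-r-1-2s}}{\prod_p\beta_p(N',s)}
=\frac{\zeta_N^{\tot}(s)}{\gamma_r(s)\Delta_N^{(r+1+s)/2}}.
\end{equation}

To embed $\Sigma_1$, first embed $\Sigma$, with saturation $\Sigma'$, and then choose the image of $y$. The projection of $L_p^\diamond\oplus\mathbb H^s$ to $\Sigma_p^\vee$ has image $\Sigma_p'^\vee$ and kernel $N_p'\oplus\mathbb H^s$. So the left side of \eqref{alpha} for $\Sigma_1$ is obtained by multiplying the summand of index $N'$ by $[N':N]\prod_p\alpha_p(N',m,\mu,s)$. The lemma now follows from \eqref{euler}, together with
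\[
\Delta_{N_1}=2m\Delta_N,\qquad \gamma_{r-1}(s)/\gamma_r(s)=2^{1-s/2}/\Gamma_\R(s+r+2).\qedhere
\]
\end{proof}

\section{Degrees of metrized line bundles}\label{s:deg}

\subsection{Faltings heights}

Let $N$ be admissible, and let $\cM_N^*$ be the normalization of $\cM^{\diamond*}$ in the coarse space of $M_N$. Its boundary has codimension at least two. For $r\ge2$ this follows from \S\ref{ss:uni}(iv) and the bound on the Witt index. For $r\le1$ the boundary is empty, since CM elliptic curves, and abelian surfaces with multiplication by a division quaternion algebra, have potentially good reduction. Hence $\cM_N^*=\mathrm{Proj}\bigoplus_a H^0(\cM_N,\omega^a)$ does not depend on $L^\diamond$.

The metric on $\omega$ is singular along the boundary, so we define heights as limits of those of \cite{BGS}. They are computed on a normal cover of neat level, and divided by its degree.

Choose Siegel modular forms $s_i$ of one weight with no common zero on the Satake compactification. They pull back to sections of some $\omega^w$. Put $\psi=w^{-1}\log\sum\|s_i\|^2$, so that $\|\cdot\|^2e^{-\psi}$ is smooth on $\cM_N^*(\C)$, and $\psi\to\infty$ at the boundary.

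On a Siegel set, $\sum|s_i|^2$ is bounded above and away from zero. Also, the unit neighborhood of a Siegel set lies in a larger one. So $\psi$ has uniformly bounded oscillation on unit balls. By Cauchy's estimates, $d\psi$ and $dd^c\psi$ are bounded for the invariant metric. In particular $\psi$ is Lipschitz. It is therefore integrable over every Shimura subvariety, because volume decays exponentially in the cusps.

Fix a smooth function $\chi$ with $0\le\chi(x)\le\max(x,0)$ and $\chi(x)=x$ for $x\ge1$, and put $\psi_t=\chi(\psi-t)$. The metrics $\|\cdot\|^2e^{-\psi_t}$ are smooth on the compactification. Their curvature forms $\Omega_t$ are bounded by a fixed multiple of $\Omega$, and equal $\Omega$ on any compact set once $t$ is large. Let $\hgt_t$ be the corresponding height. We only consider cycles whose horizontal components are Shimura subvarieties.

\begin{lemma}\label{heights}
The limit $\hgt=\lim_{t\to\infty}\hgt_t$ exists, and is independent of the choices. It has the following properties.
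\begin{enumerate}
\item Let $\Psi$ be a rational section of $\omega^a$, whose divisor is such a cycle and for which $\log\|\Psi\|$ is integrable. Then
\[
a\cdot\hgt(\cM_N)=\hgt(\dv\,\Psi)-\int_{M_N(\C)}\log\|\Psi\|\,\Omega^r .
\]
\item Let $p_1,p_2\colon\cM'\to\cM_N[1/\ell]$ be finite \'etale of degree $d$, with $p_1^*\hw\simeq p_2^*\hw$. Then $\hgt(p_{2*}p_1^*\cZ)\equiv d\cdot\hgt(\cZ)$ modulo $\Q\log\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The heights of $\cZ$ for two truncations differ by a sum of integrals $\frac12\int_{\cZ(\C)}(\psi_t-\psi'_{t'})\,\Omega_t^b\,\Omega_{t'}'^{\,c}$. These tend to $0$ by dominated convergence. Part (i) holds for each $t$, and passes to the limit for the same reason.

For (ii), the normalizations of $\cM_N^*[1/\ell]$ along $p_1$ and $p_2$ coincide, both being the Proj of the ring of sections of $\omega$ on $\cM'$. Extend this to a projective model over $\Z$ that dominates both maps. The two pullbacks of $\omega$ then differ by a $\Q$-divisor above $\ell$, which changes heights by $\Q\log\ell$. The two truncations have the same limit, as before.
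\end{proof}

Let $\Phi$ be an integrable Green function for a combination $\cZ$ of special divisors. The intersection of $(\cZ,\Phi)+a\hT$ with $\hw^r$ is
\begin{equation}\label{pairing}
\hgt(\cZ)+\frac12\int_{M_N(\C)}\Phi\,\Omega^r-a\cdot\hgt(\cM_N).
\end{equation}
By Lemma \ref{heights}(i) this depends only on the arithmetic divisor class. For $r=0$ it is the usual arithmetic degree. We extend it linearly to complex coefficients.

\subsection{The calculation of the pullback}\label{ss:pullback}

Near a geometric point of $\cY$, consider the branches $\cZ_x$ of the divisors $\cZ(m,\mu)$ through its image. Let $\eta_x$ be an equation of $\cZ_x$, and put $c(x)=c_f^+(-m,\mu)$. By \eqref{decomp} we have $x=x_0+\lambda$, so $P(x)=P(Q(x_0),\lambda)$ is defined. It is locally constant on $\cZ_x\times_\cM\cY$.

The formal products $\bigotimes_xi^*\mathcal O(\cZ_x)^{c(x)P(x)}$ therefore glue. We metrize the result by declaring that $-\log\|\bigotimes_x\eta_x^{-c(x)P(x)}\|^2$ is the restriction to $Y(\C)$ of
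\begin{equation}\label{metric}
\Phi(f,z,P_z)+\sum_xc(x)P_z(x)\log|\eta_x|^2 .
\end{equation}
Here $P_z$ is the average of $P$ over the rotations of $z$. The function \eqref{metric} is smooth by Proposition \ref{sing}. Adding $c_f^+(0,0)P(0)\hT$ gives the class $i_P^*\widehat\cZ(f)$. For $P=1$ this is the ordinary pullback of $\widehat\cZ(f)$.

For admissible $N$, recall the series $B_N$ of \eqref{BN}, and put
\[
F_N=B_N+\cE_N .
\]

\begin{proposition}\label{reduction}
We have
\[
[\widehat\cZ(f):\cY]_P=\deg(Y)\big(\langle f,F_{L_0}\rangle_P-L'_{L_0}(\xi(f),P,0)\big).
\]
\end{proposition}

\begin{proof}
By \eqref{decomp}, the branches with $(x_0,\nu)\ne(0,0)$ pull back to the branches of the divisors $\cZ_{L_0}(m_0,\nu)$. Each remaining branch has $x=\lambda$ and contains $\cY$. For it, \eqref{conormal} identifies $i^*\mathcal O(\cZ_x)$ with $\omega^{-1}$.

Over $\C$ take $\eta_\lambda=[\lambda,z]$, where $z$ is a local generator of $\omega$. Then $\eta_\lambda^{-1}$ corresponds to $z^{-1}$. By \eqref{proj} and Proposition \ref{sing}, at a general point of $Y(\C)$ the function $\Phi+\sum_\lambda c(\lambda)P_z(\lambda)\log|\eta_\lambda|^2$ extends with the value
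\[
\Phi(f,z,P)-\sum_\lambda c(\lambda)P(\lambda)\log\|z^{-1}\|^2 .
\]
So each such branch contributes $c(\lambda)P(\lambda)\hT$. Altogether,
\[
i_P^*\widehat\cZ(f)=\Big(\Big\langle f,\sum_{(m,\nu)\ne(0,0)}\cZ_{L_0}(m,\nu)q^m\varphi_\nu\Big\rangle_P,\ \Phi(f,z,P)\Big)+\langle f,\varphi_0\rangle_P\,\hT .
\]
Now apply \eqref{pairing} and Proposition \ref{green}.
\end{proof}

\section{Heights of special divisors}\label{s:heights}

In this section $N$ is admissible of signature $(r,2)$.

\subsection{Modularity}

\begin{proposition}\label{modular}
The series $F_N$ is the expansion at $\infty$ of a meromorphic modular form of weight $\kappa_0$ and representation $\rho_N$. Its coefficients span a finite dimensional $\Q$-vector space.
\end{proposition}

\begin{proof}
Take $\Sigma$ as in Lemma \ref{span}, and glue it to $N$ to get $L^\diamond$. Let $f$ be weakly holomorphic of level one and weight $2-e$, with integral coefficients. By \cite[Theorem A]{HM}, after replacing $f$ by a multiple, there is a rational section $\Psi$ of $\omega^{c_f^+(0,0)}$ on $\cM^\diamond$ with
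\[
\dv\,\Psi=\sum_{m>0}c_f^+(-m,0)\,\cZ_{L^\diamond}(m,0),\qquad-\log\|\Psi\|^2=\Phi(f).
\]
So $\widehat\cZ(f)$ is trivial. Also $\xi(f)=0$. Proposition \ref{reduction} for $N\subset L^\diamond$ and $P=1$ shows that $f\cdot\{F_N,\Theta_\Sigma\}$ has constant term zero. As this holds for all $f$, Serre duality \cite[Theorem 3.1]{Bor2} gives
\begin{equation}\label{system}
\{F_N,\Theta_\Sigma\}\in M_e(\SL_2(\Z)).
\end{equation}

The series $F_N$ is even, and by Lemma \ref{indep} it does not depend on $\Sigma$. By Lemma \ref{span}, finitely many of the equations \eqref{system} determine it. Cramer's rule shows that it is meromorphic. It also proves the last claim, since the theta series and a basis of $M_e(\SL_2(\Z))$ have rational coefficients. Every transform $F_N|_{\kappa_0,\rho_N}\delta$ is even and solves the same equations, so it equals $F_N$.
\end{proof}

\subsection{CM points}

\begin{proposition}\label{cm}
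If $r=0$ then $F_N=0$.
\end{proposition}

\begin{proof}
For $m>0$ let $\mathrm{Diff}(m)$ be the set of primes $p$ for which $N_{\Q_p}$ does not represent $m$. It is not empty, because $N$ is negative definite. We claim that
\begin{equation}\label{diff}
F_N(m,\mu)\in\sum_{p\in\mathrm{Diff}(m)}\Q\log p .
\end{equation}

Let $\chi$ be the quadratic character of $N$. The Euler product in \eqref{euler} is $L(s+1,\chi)^{-1}$ times finitely many rational functions of the $p^{-s}$. Those with $p\in\mathrm{Diff}(m)$ vanish at $s=0$. By the class number formula, the remaining factor is rational at $s=0$. This proves the claim for $a_N(m,\mu)$.

Now take a geometric point $x$ of $\cZ_N(m,\mu)$ in characteristic $p$. There $\cA_N$ is the product of its graded pieces, which are elliptic curves $E^\pm$. For $y\in N_\Q$ let $r_y(a)=\epsilon(a)y$. Then $r_y$ anticommutes with $x$, and $(cx+r_y)^2=c^2m-Q(y)$. So the elements $cx+r_y$ span a subspace of dimension three in each $\Hom(E^\pm,E^\mp)_\Q$, and the curves are supersingular. Nonzero elements of $\Hom(E^\pm,E^\mp)\otimes\Q_p$ are then invertible. Hence $m\ne Q(y)$ for all $y\in N_{\Q_p}$, that is, $p\in\mathrm{Diff}(m)$. This proves \eqref{diff}.

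The nonconstant coefficients of $B_N$ are nonnegative, and those of $\cE_N$ grow polynomially. By \eqref{system} those of $F_N$ grow polynomially too, so $F_N\in M_1(\rho_N)$. This space has a basis with rational coefficients \cite{McG}. Fix $p$, and apply to the coefficients a $\Q$-linear map $\C\to\Q$ that sends $\log p$ to $1$ and kills the logarithms of the other primes. By \eqref{diff} and Lemma \ref{uncertainty} the resulting form is zero. As $p$ is arbitrary, \eqref{diff} shows that $F_N$ is constant, and so it vanishes.
\end{proof}

\subsection{Hecke correspondences}

\begin{proposition}\label{hecke}
If $r>0$ then $F_N$ is a linear combination of the series $E_{N'}(\tau,0)$ with $N'\supset N$.
\end{proposition}

\begin{proof}
By \S\ref{ss:models}, the constant term of $F_N$ is supported on cosets $\nu$ of integral norm, and depends only on the group generated by $\nu$. So it is the constant term of such a combination. Subtract this from $F_N$, and call the difference $C$. We must show that $C=0$.

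Let $\ell\nmid2\Delta_N$ be a prime, and let $m>0$ be an $\ell$-adic unit. Let $t$ be the number of isotropic lines in $N/\ell N$, and $t'$ the number of those orthogonal to a given vector of norm $m$. Put $\lambda_\ell(m)=t-t'+1=\ell^r+O(\ell^{r-1})$. We claim that
\begin{equation}\label{relation}
C(\ell^2m,\ell\mu)\equiv\lambda_\ell(m)\,C(m,\mu)\pmod{\Q\log\ell}.
\end{equation}

The $t$ Kneser neighbors of $N_\ell$ define a finite \'etale correspondence $T$ of degree $t$ on $\cM_N[1/\ell]$. Along it the Kuga--Satake schemes are related by an isogeny of $\ell$-power degree, which identifies the bundles $\hw$ and the special quasi-endomorphisms. A vector $x$ of norm $m$ lies in $t'$ neighbors if $x\in N_\ell$, in one neighbor if $\ell x$ is primitive in $N_\ell$, and in none otherwise. So over $\Z[1/\ell]$,
\[
T\cZ_N(m,\mu)=\cZ_N(\ell^2m,\ell\mu)+(t'-1)\cZ_N(m,\mu).
\]
By Lemma \ref{heights}(ii), the series $B_N$ satisfies \eqref{relation}.

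In \eqref{euler}, passing from $(m,\mu)$ to $(\ell^2m,\ell\mu)$ changes only $m^{(r+s)/2}$ and $\alpha_\ell$. So $e_N$ is multiplied by a rational function $R(\ell^{-s})$ over $\Q$, which is the same for all $N'\supset N$. Let $n_m$ count the vectors of norm $m$ in $N/\ell N$. Separating primitive from imprimitive vectors gives $R(1)=1+\ell^r(\ell-1)t/n_m$. Counting the pairs of such a vector and an isotropic line not orthogonal to it gives $n_m(t-t')=t(\ell-1)\ell^r$. Thus $R(1)=\lambda_\ell(m)$. So each $E_{N'}(\tau,0)$ satisfies \eqref{relation} with equality. Since $e_N(m,\mu,0)\in\Q$, the series $\cE_N$ satisfies \eqref{relation} too. This proves the claim.

The coefficients of $C$ span a finite dimensional $\Q$-space, which contains $\log\ell$ for only finitely many $\ell$. For all other $\ell$, \eqref{relation} is an equality. From now on we take $\ell\equiv-1$ modulo a sufficiently divisible integer. As $C$ is even, for such large $\ell$ we have
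\begin{equation}\label{exact}
C(\ell^2m,\mu)=\lambda_\ell(m)\,C(m,\mu).
\end{equation}

Suppose that the component $C_\mu$ has a pole. Let $\tau_1,\dots,\tau_b$ be its poles of greatest height $v_0$, taken modulo $\Z$. Then
\[
C(m,\mu)=\sum_aR_a(m)e^{-2\pi im\tau_a}+O(e^{2\pi mv_1}),
\]
with nonzero polynomials $R_a$ and $v_1<v_0$. For large $\ell$ the numbers $e^{2\pi i\ell^3\tau_a}$ are distinct. So along a progression $m_0+\ell\Z$ of $\ell$-adic units, $\limsup|C(\ell^2m,\mu)|^{1/m}=e^{2\pi\ell^2v_0}$. By \eqref{exact} this is at most $e^{2\pi v_0}$, which is absurd. Hence $C$ is a cusp form of weight $1+r/2$.

Now fix $(m,\mu)$ and let $\ell\to\infty$. If $r\ge2$ then $C(\ell^2m,\mu)=o(\ell^r)$, by Hecke's bound for $r\ge3$ and Rankin's for $r=2$. So $C(m,\mu)=0$.

If $r=1$, write $C_\mu=C'+C''$. Here $C'$ is a combination of unary theta series $\sum_a\chi(a)\,a\,q^{ca^2}$ with $\chi$ odd and periodic, and $C''$ is orthogonal to all of these. The Shimura lifts of $C''$ are cuspidal \cite{Cip}, so $C''(\ell^2m)=o(\ell)$. Our choice of $\ell$ gives $C'(\ell^2m)=-\ell\,C'(m)$. Then \eqref{exact} yields $C''=-2C'$, and both vanish.
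\end{proof}

A combination of the $E_{N'}(\tau,0)$ is the Eisenstein series built from its own constant term. So for $r>0$ the series $B_N$ is determined by its constant term.

\subsection{The constant term}

\begin{lemma}\label{genus}
Let $r>0$ and $g\in\mathrm O(N_\Q)(\A_f)$. The isomorphism of discriminant groups induced by $g$ carries $B_N$ to $B_{gN}$.
\end{lemma}

\begin{proof}
If $\det g_p$ is independent of $p$, then $g$ is a rational isometry times the image of an element of $G_N(\A_f)$, and the claim follows from \S\ref{ss:models}. In general it is enough to compare the constant terms at a coset $\nu$ whose order is a power of a prime $p$. Every $\Z_\ell$-lattice has a reflection. So we can make the determinant constant without changing $gN$ or $g_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If $r=0$ then $\mathbb E'_N(\tau,0)=E_N'(\tau,0)$, and Proposition \ref{cm} applies.

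For $r>0$ we fix a large $L^\diamond$, and treat all its admissible primitive sublattices $N=\Sigma^\perp$ with $r>0$ at once. Multiply all the functions $\zeta_N(s)$ by a common factor $c_0e^{c_1s}$, chosen so that
\begin{equation}\label{I}
\vol(\cZ(\Sigma))=\zeta_N^{\tot}(0),\qquad\hgt(\cZ(\Sigma))=(\zeta_N^{\tot})'(0)
\end{equation}
holds for $\Sigma=0$. This does not affect Lemma \ref{density}. With $g$ as in \eqref{generic}, put
\[
B_\Sigma^{\tot}=\sum_g\vol(M_{N_g})B_{N_g},\qquad E_N^{\tot}(\tau,s)=\sum_{N'\supset N}[N':N]^{-s}\zeta_{N'}(s)E_{N'}(\tau,s).
\]
By induction on the rank $d$ of $\Sigma$ we prove both \eqref{I} and
\begin{equation}\label{II}
B_\Sigma^{\tot}=\text{the holomorphic part of }-(E_N^{\tot})'(\tau,0).
\end{equation}

Assume \eqref{I} in rank $d$. It then holds for all $\Sigma'\supset\Sigma$, so the components with $\Sigma_g=\Sigma'$ have total volume $\zeta_{N'}(0)$. By Proposition \ref{hecke}, the two sides of \eqref{II} differ by a combination of the $E_{N'}(\tau,0)$. It is therefore enough to compare constant terms.

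Let $\nu$ have integral norm and order $t$, and put $\Sigma^+=\Sigma+\Z\tilde\nu$. By Proposition \ref{cycles}(ii) and Lemma \ref{heights}(i), the coefficient of $q^0\varphi_\nu$ on the left is
\[
-\hgt(\cZ(\Sigma^+))+\log t\cdot\vol(\cZ(\Sigma^+)).
\]
On the right it is the derivative at $s=0$ of $-t^{-s}\zeta^{\tot}_{N+\Z\nu}(s)$. These agree by \eqref{I} for $\Sigma^+$. This proves \eqref{II} in rank $d$.

Next let $\Sigma_1=\Sigma\oplus\Z y$ have rank $d+1$. If $N_1=\Sigma_1^\perp$ is admissible of positive dimension, then $N$ is admissible too. By Proposition \ref{cycles}(i), the height of $\cZ(\Sigma_1)$ is the coefficient of $q^m\varphi_\mu$ in $B_\Sigma^{\tot}$. By \eqref{II} and Lemma \ref{density} this is $(\zeta_{N_1}^{\tot})'(0)$. In the same way, \eqref{volume} gives the volume. This proves \eqref{I} in rank $d+1$.

The last step only needs $N$ to be admissible. Apply it to the anisotropic lattice $N$ with form $2c^2-(a^2+ab+b^2)$, and its sublattice $N_1$ defined by $c=0$. With $\chi$ the character of $\Q(\sqrt{-3})$, we get
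\[
\frac{\hgt(\cM_{N_1})}{\vol(M_{N_1})}=c_1+\frac d{ds}\log\big(3^{s/2}\,\Gamma_\R(s+2)\,L(s+1,\chi)\big)\Big|_{s=0}.
\]
By the Chowla--Selberg formula, in the form of \cite[\S5.3]{AGHM}, the left side is
\[
-\frac{L'(0,\chi)}{L(0,\chi)}-\frac12\log\frac3{4\pi}+\frac\gamma2 .
\]
The functional equation of $L(s,\chi)$ now shows that $c_1=0$.

Finally, apply M\"obius inversion to \eqref{II} over the overlattices of $N$. On the left there remain the components with $\Sigma_g=\Sigma$. By Witt's theorem and Lemma \ref{genus}, they contribute $\zeta_N(0)B_N$. The M\"obius function of finite abelian groups is multiplicative. It equals $(-1)^ip^{i(i-1)/2}$ on $\F_p^i$, and vanishes on all other $p$-groups. So the $q$-binomial theorem gives
\[
\sum_{N\subset N''\subset N'}\text{M\"ob}(N''/N)\,[N':N'']^{-s}=[N':N]^{-s}\prod_p\prod_{i=0}^{d_p-1}(1-p^{s+i}).
\]
Hence on the right there remains the holomorphic part of $-\zeta_N(0)\,\mathbb E_N'(\tau,0)$. The formula for $\hgt(\cM_N)$ is the coefficient of $q^0\varphi_0$.
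\end{proof}

\subsection{The main result}\label{ss:main}

\begin{proof}[Proof of Theorem \ref{A}]
The difference
\[
G=\mathbb E_{L_0}'(\tau,0)-E_{L_0}'(\tau,0)=\sum_{N\supset L_0}w'_{N/L_0}(0)\,E_N(\tau,0)
\]
is a holomorphic modular form, and Theorem \ref{B} says that $F_{L_0}=-G$. Apply \eqref{stokes} to the holomorphic form $[G]_P$, and let $T\to\infty$. By \eqref{unfold},
\[
\langle f,G\rangle_P=\sum_{N\supset L_0}w'_{N/L_0}(0)\,L_N(\xi(f),P,0)=\mathcal L'(\xi(f),P,0)-L'_{L_0}(\xi(f),P,0).
\]
Substituting this in Proposition \ref{reduction} gives
\[
[\widehat\cZ(f):\cY]_P=-\deg(Y)\cdot\mathcal L'(\xi(f),P,0).\qedhere
\]
\end{proof}

\end{document}
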